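# Liouville theorems and far fields for steady Boltzmann flows with finite entropy production

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study steady solutions of arbitrary size to the cutoff Boltzmann equation with $-3<\gamma\le1$ that are bounded, stay away from vacuum, and have finite total entropy production. In a three-dimensional exterior domain, every such solution has a Maxwellian limit at infinity. If the limit is moving, at any Mach number, the deviation from it is given by the fundamental solution of the linearized Navier–Stokes–Fourier system up to a square integrable remainder. This is a kinetic version of Babenko's theorem. We also show that no relative entropy is exchanged with infinity, which gives a Liouville theorem in the whole space and Oswatitsch's drag formula. These last conclusions hold for supersonic plane flows as well. The proof uses a Korn inequality for the logarithm of the local Maxwellian to reduce the problem to a forced Euler system.

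## 1. Introduction

### 1.1. Steady Boltzmann equation

A steady flow of a rarefied gas is described by a density $F=F(x,v)\ge0$ satisfying
$$v\cdot\nabla_xF=Q(F,F),\qquad x\in\Omega\subset\mathbb R^d,\quad v\in\mathbb R^3. \tag{1.1}$$
We take $d=3$, or $d=2$ for plane flows, in which case $\partial_3=0$. The collision operator is
$$Q(f,f)=Q^+(f,f)-\nu_f f=\iint B\,(f'f_*'-ff_*)\,dv_*d\sigma,\qquad \nu_f=\iint Bf_*\,dv_*d\sigma .$$
Here $\sigma\in\mathbb S^2$, and $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
$$v'=\tfrac12(v+v_*+|v-v_*|\sigma),\qquad v_*'=\tfrac12(v+v_*-|v-v_*|\sigma).$$
With $\cos\theta=\sigma\cdot(v-v_*)/|v-v_*|$, we assume that
$$B=|v-v_*|^\gamma b(\cos\theta),\qquad -3<\gamma\le1,$$
where $b$ is measurable, positive and bounded. This covers hard spheres and the hard and soft potentials with Grad's cutoff.

The collision invariants are the linear combinations of $1$, $v$ and $|v|^2$. A Maxwellian is a function $\rho(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$ with $\rho,T>0$, and its sound speed is $c=\sqrt{5T/3}$. We write $M_f$ for the Maxwellian with the mass, momentum and energy of $f$. The entropy production and the relative entropy density are
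$$D(f)=\frac14\iiint B\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,dv\,dv_*d\sigma,\qquad h(f|M)=f\log\frac fM-f+M .$$

### 1.2. Flows with finite entropy production

The steady Navier–Stokes flows past a body constructed by Leray [18] have a finite Dirichlet integral, and his construction gives little else about their behavior at infinity. It took forty years to show that they have the expected wake and energy balance when the velocity at infinity is nonzero [2, 13]. For (1.1), the Dirichlet integral is replaced by the total entropy production. We ask the same question in the following class.

For $K>0$, let
$$\mathcal C_K=\Big\{f:\ 0\le f\le K\langle v\rangle^{-20},\ \int f\,dv\ge 1/K\Big\}.$$

**Definition 1.1.** Let $\Omega=\{|x|>R_0\}$. A *D-solution* is a distributional solution of (1.1) in $\Omega$ such that $F(x,\cdot)\in\mathcal C_K$ for some $K$ and almost all $x$, and
$$\int_\Omega D(F)\,dx<\infty .$$

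No boundary condition, smallness, smoothness or spatial decay is required.

A *cutoff* is a smooth function $0\le\zeta\le1$ that vanishes near $\{|x|\le R_0\}$ and equals $1$ near infinity. Put $\mathcal F_\zeta[g]=\iint (v\cdot\nabla\zeta)\,g\,dv\,dx$ and
$$\mathfrak m=\mathcal F_\zeta[F],\qquad \mathbf f=-\mathcal F_\zeta[vF],\qquad \mathcal Q=\mathcal F_\zeta\big[\tfrac12|v|^2F\big],\qquad \mathcal S=\int\zeta D(F)\,dx-\mathcal F_\zeta[F\log F].$$
These quantities do not depend on $\zeta$, by Lemma 4.1. For a flow past a body, they are the emitted mass, the force on the body, the emitted energy, and the total entropy supplied by the body and by collisions.

Next, fix a Maxwellian $\mu$, and let $\psi=(\psi_0,\dots,\psi_4)$ be a basis of the collision invariants that is orthonormal in $L^2(\mu\,dv)$. Set
$$L\phi=\iint B\mu_*\,\delta\phi\,dv_*d\sigma,\qquad \delta\phi=\phi+\phi_*-\phi'-\phi_*',$$
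$$A_j=\int v_j\,\psi\otimes\psi\,\mu\,dv,\qquad X_j=v_j\psi-A_j\psi,\qquad \Gamma_{jk}=\int \hat X_j\otimes X_k\,\mu\,dv .$$
Here $\hat X_j=L^{-1}X_j$ is taken orthogonal to the invariants; see Lemma 2.2. The matrix
$$\mathcal P(\xi)=iA(\xi)+\Gamma(\xi),\qquad A(\xi)=\xi_jA_j,\qquad\Gamma(\xi)=\xi_j\xi_k\Gamma_{jk},$$
is the symbol of the steady Navier–Stokes–Fourier system linearized at $\mu$. It is invertible for small $\xi\neq0$, by Lemma 3.5. Let $\varphi\in C_c^\infty$ have small support and equal $1$ near $0$, and define $\mathcal E$ by $\widehat{\mathcal E}=\varphi\,\mathcal P^{-1}$. Thus $\mathcal E$ is the low-frequency part of the fundamental solution.

### 1.3. Notations

We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and sum over repeated spatial indices. The norm $\|\cdot\|_p$ is that of $L^p$ in the relevant variable, and $\|g\|_{(\gamma)}=\|\langle v\rangle^{\gamma/2}g\|_{L^2_v}$. In Section 2, constants depend on $K$, $B$ and $\mu$. In Section 3 they may also depend on the solution. The symbol $O(g)$ stands for a scalar or tensor function bounded by $Cg$, and $\nabla^2O(g)$ for a sum of second derivatives of such functions.

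### 1.4. Main results

In the statements below, $M_\infty$ has parameters $\rho_\infty,u_\infty,T_\infty$ and sound speed $c_\infty$, and $\psi,\mathcal E$ are taken at $\mu=M_\infty$.

**Theorem 1.2.** *Let $d=3$ and let $F$ be a D-solution. There is a unique Maxwellian $M_\infty$ with $\|F-M_\infty\|_{L^1_v}\in L^6(\Omega)$. If $u_\infty\ne0$, then*
$$\|F-M_\infty\|_{L^1_v}\in L^q(\Omega)\quad\text{for all }q>2, \tag{1.2}$$
*and, with $\mathcal J=\mathcal F_\zeta[\psi F]\in\mathbb R^5$,*
$$\big\|F-M_\infty\big(1+\psi\cdot\mathcal E(x)\mathcal J\big)\big\|_{L^1_v}\in L^2(\Omega). \tag{1.3}$$
*If in addition $\mathfrak m=0$ and $(\mathbf f,\mathcal Q)\ne0$, then (1.2) fails for $q=2$.*

**Theorem 1.3.** *Let $F$ be a D-solution, and assume one of the following.*

*(A) $d=3$, and the limit in Theorem 1.2 has $u_\infty\neq0$.*

*(B) $d=2$, and for a Maxwellian $M_\infty$ with $u_{\infty,1}^2+u_{\infty,2}^2>c_\infty^2$,*
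$$\int_{|y-x|<1}\|F(y,\cdot)-M_\infty\|_{L^1_v}\,dy\to0\qquad\text{as }|x|\to\infty .$$

*Then, for every cutoff $\zeta$,*
$$\int\zeta D(F)\,dx=\mathcal F_\zeta[h(F|M_\infty)]. \tag{1.4}$$
*In particular, if $\mathfrak m=0$, then*
$$u_\infty\cdot\mathbf f+\mathcal Q=T_\infty\,\mathcal S. \tag{1.5}$$
*If $F$ is the restriction of a solution on $\mathbb R^d$ with $0\le F\le K\langle v\rangle^{-20}$, then that solution equals $M_\infty$ almost everywhere.*

**Remark 1.4.** Identity (1.5) is the kinetic form of Oswatitsch's formula [22]. For a specularly reflecting body, $\mathcal Q=0$ and $\mathcal S$ is the entropy produced in the gas. The drag is then positive whenever entropy is produced. Theorem 1.3 also rules out localized traveling waves in $\mathbb R^3$ that have finite entropy production and move relative to the ambient gas.

**Remark 1.5.** Finite entropy production cannot simply be dropped. The planar hard-sphere shock profiles [5, 20] take values in some $\mathcal C_K$ and have no limit at infinity. We do not treat plane flows with Mach number at most one. Nor do we decide the Liouville property when $d=3$ and $u_\infty=0$, which is the analogue of Leray's Liouville problem for the Navier–Stokes equations. The bounds in Definition 1.1 are hypotheses, and no existence result is claimed.

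### 1.5. Relevant literature

For incompressible flows, the theory described above is due to Finn [13] and Babenko [2]; see Galdi [14, Chapter X] for a complete account, and Gilbarg and Weinberger [15] for plane flows. Liouville theorems for barotropic compressible flows can be found in [7, 19].

For the Boltzmann equation, Ukai and Asano [24] constructed steady flows past a convex body with small velocity at infinity. Esposito, Guo and Marra [12] constructed such flows in the hydrodynamic regime. These solutions are small, and their decay is part of the construction. On a torus, steady solutions are Maxwellian by the $H$-theorem [1]. That argument does not apply in an unbounded domain, because the entropy flux through large spheres is not controlled. We know of no earlier result that controls this flux, or determines the far field, for steady Boltzmann flows assumed only to satisfy Definition 1.1.

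Our proof has three steps. First, we renormalize (1.1) by a truncated logarithm. This gives a *linear* Korn system for the coefficients of $\log M_F$, whose right side is bounded by the entropy production. Korn's inequality plays a related role in the work of Desvillettes and Villani [9].

Second, when $d=3$, we follow Galdi's idea of treating the gradient of the solution as a potential that is small at infinity. In place of the usual Oseen estimates we use Hörmander's $L^p$–$L^q$ multiplier theorem [17]. It depends only on the measure of the level sets of the symbol, so it covers subsonic, sonic and supersonic flows together.

Third, in the plane the gradient is no longer a critical potential. There we use truncated Riemann invariants and an interaction functional of Glimm–Bony type [3].

### 1.6. Outline of the paper

Section 2 contains two estimates on the collision operator. Section 3 reduces the problem to a forced Euler system, treats the two dimensions, and proves the theorems. The local balance laws and the multiplier estimates are proved in the Appendix.

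## 2. Preliminary estimates on the collision operator

For $f\in\mathcal C_K$, the parameters of $M_f$ lie in a compact set. In particular, the temperature is bounded below because $f\le K$. Hence $M_f\le C\langle v\rangle^{-20}$ and $|\log M_f|\le C\langle v\rangle^2$. By the inequalities of Peetre and Hölder, there is $p=p(\gamma)<\infty$ such that
$$\int|v-v_*|^\gamma|g_*|\,dv_*\le C\langle v\rangle^\gamma\|\langle v\rangle^3g\|_{L^1\cap L^p}. \tag{2.1}$$

We use two known results. The first is the coercivity estimate of Mouhot [21, Theorem 1.1]. If $M$ is a Maxwellian and $\Pi$ is the $L^2(M\,dv)$ projection onto the invariants, then for $\phi\in L^2(\langle v\rangle M\,dv)$,
$$\iiint BMM_*|\delta\phi|^2\ge c_0\,\|\sqrt M(\phi-\Pi\phi)\|_{(\gamma)}^2 . \tag{2.2}$$
By translation and dilation, $c_0>0$ is uniform on compact sets of parameters.

The second is the estimate of Bouchut and Desvillettes [4]. For a kernel $b_1(|v-v_*|)\,b(\cos\theta)$ with $|b_1(r)|\le C(1+r)$ and $b$ bounded,
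$$\|Q^+(f,f)\|_{\dot H^1}\le C\|\langle v\rangle f\|_2^2. \tag{2.3}$$

Inequalities like (2.4) below were recently obtained by Wang and Li [25] under other assumptions on $f$. Linearization in $\sqrt f$ is familiar from hydrodynamic limits [16]. We give a short proof for the class $\mathcal C_K$.

**Lemma 2.1.** *Let $f\in\mathcal C_K$, $M=M_f$, $G=f-M$ and $\mathfrak d=\min\{1,D(f)^{1/2}\}$. Then*
$$\|\sqrt f-\sqrt M\|_{(\gamma)}\le C\mathfrak d, \tag{2.4}$$
$$\|\langle v\rangle^7G\|_{L^1\cap L^2}+\|Q(f,f)\|_1\le C\mathfrak d,\qquad \int|v|\,h(f|M)\,dv\le C\mathfrak d^{4/3}. \tag{2.5}$$

*Proof.* Put $g=\sqrt f-\sqrt M$, so that $|g|\le C\langle v\rangle^{-10}$. We have
$$\iiint B\Big(\sqrt{f'f'_*}-\sqrt{ff_*}\Big)^2\le D(f). \tag{2.6}$$
The bound on $\|Q(f,f)\|_1$ follows by the Cauchy–Schwarz inequality.

*Step 1: $\|g\|_2\to0$ as $D(f)\to0$, uniformly on $\mathcal C_K$.* Let $f_n\in\mathcal C_K$ with $D(f_n)\to0$. Along a subsequence, $f_n\rightharpoonup f\in\mathcal C_K$, and $\nu_{f_n}\to\nu_f>0$ pointwise.

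The part of $Q^+(f_n,f_n)$ with $|v-v_*|<\epsilon$ has $L^1$ norm at most $C\epsilon^{3+\gamma}$. The rest is bounded in $L^1\cap\dot H^1$ by (2.3). So $Q^+(f_n,f_n)$ is relatively compact in $L^1_{\rm loc}$. Since
$$f_n=\nu_{f_n}^{-1}\big(Q^+(f_n,f_n)-Q(f_n,f_n)\big),$$
a further subsequence converges to $f$ almost everywhere.

By (2.6) and Fatou's lemma, $f'f_*'=ff_*$ almost everywhere, so $f$ is a Maxwellian [6, Chapter 3]. Dominated convergence gives $M_{f_n}\to f$, and the claim follows.

*Step 2: linearization.* With $\phi=g/\sqrt M$,
$$\sqrt{ff_*}-\sqrt{f'f_*'}=\sqrt{MM_*}\,\delta\phi+gg_*-g'g_*' .$$
Hence (2.2), (2.6) and (2.1) give
$$\|\sqrt M(\phi-\Pi\phi)\|_{(\gamma)}\le CD(f)^{1/2}+C\|g\|_{(\gamma)}\|\langle v\rangle^3g^2\|_{L^1\cap L^p}^{1/2}.$$
The function $G=2\sqrt Mg+g^2$ has zero mass, momentum and energy. Therefore
$$\|\sqrt M\,\Pi\phi\|_{(\gamma)}\le C\int\langle v\rangle^2g^2\,dv\le C\|g\|_{(\gamma)}\|\langle v\rangle^{2-\gamma/2}g\|_2 .$$
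By Step 1 and the pointwise bound on $g$, the factors multiplying $\|g\|_{(\gamma)}$ are small when $D(f)$ is small. They can then be absorbed, which proves (2.4) for small $D(f)$. When $D(f)$ is bounded below, (2.4) is trivial.

*Step 3: the remaining bounds.* The estimate of $G$ follows from $\langle v\rangle^7|G|\le C\langle v\rangle^{-3}|g|$ and $\gamma>-3$. Finally,
$$h(f|M)\le Cg^2\big(1+\log_+(f/M)\big)\le C\langle v\rangle^2g^2,$$
and
$$\int\langle v\rangle^3g^2\le\|g\|_{(\gamma)}^{4/3}\Big(\int\langle v\rangle^{9-2\gamma}g^2\Big)^{1/3}\le C\mathfrak d^{4/3}.\qquad\square$$

For soft potentials, $L$ has no spectral gap. To invert it we rescale the equation so that the collision frequency becomes constant. A rescaling of this kind is used for steady problems in [10, 11].

**Lemma 2.2.** *Let $X$ be a polynomial of degree at most three that is orthogonal to the invariants in $L^2(\mu\,dv)$. Then $L\hat X=X$ has a solution with $|\hat X|\le C\langle v\rangle^6$. For $f\in\mathcal C_K$, in the notation of Lemma 2.1,*
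$$\Big|\int\hat X\,Q(f,f)\,dv+\int XG\,dv\Big|\le C\mathfrak d\,\big(\mathfrak d+\|\langle v\rangle^7(M-\mu)\|_{L^1\cap L^2}\big). \tag{2.7}$$

*Proof.* Let $\nu=\nu_\mu$, which is continuous and comparable to $\langle v\rangle^\gamma$. Write $\nu^{-1}L=I-\mathcal K$ on the space $\mathcal Y$ with norm $\|\langle v\rangle^{-6}\phi\|_\infty$.

The operator $\mathcal K$ averages $\phi'+\phi'_*-\phi_*$ against the probability measure $\nu^{-1}B\mu_*\,dv_*d\sigma$. Under this measure the moments of $v_*$ are bounded uniformly in $v$. Moreover,
$$|v'|\le|v|\cos\tfrac\theta2+2|v_*|,\qquad |v_*'|\le|v|\sin\tfrac\theta2+2|v_*|.$$
It follows that
$$\limsup_{R\to\infty}\|\mathbf 1_{|v|>R}\mathcal K\|_{\mathcal Y\to\mathcal Y}\le\frac{\int b\,(\cos^6\frac\theta2+\sin^6\frac\theta2)\,d\sigma}{\int b\,d\sigma}<1 .$$

With $z=v_*-v$, the outgoing velocities are $v+\frac12(z\pm|z|\sigma)$. For fixed $\sigma$, these maps of $z$ have nonzero Jacobian almost everywhere. Also, $v\mapsto B\mu(v+z)$ is continuous into $L^1(\langle z\rangle^6dz\,d\sigma)$. Hence $\mathcal K\phi(v)=\int k(v,y)\phi(y)\,dy$, where $v\mapsto k(v,\cdot)$ is continuous into $L^1(\langle y\rangle^6dy)$. By the Arzelà–Ascoli theorem, $\mathbf 1_{|v|\le R}\mathcal K$ is compact.

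Thus $I-\mathcal K$ is Fredholm of index zero. By (2.2), its kernel is the five-dimensional space of invariants. Its range lies in $\{\phi:\int\phi\,\psi\,\nu\mu\,dv=0\}$, which has codimension five, so the range equals this space. It contains $X/\nu$, because $3-\gamma<6$. This gives $\hat X$.

Now insert $f=M+G$ into $\int\hat XQ(f,f)=-\frac12\iiint Bff_*\,\delta\hat X$. We obtain
$$\int\hat XQ(f,f)=-\int G\,L\hat X-\iiint BG\,\big(M-\mu+\tfrac12G\big)_*\,\delta\hat X .$$
We have $|\delta\hat X|\le C\langle v\rangle^6\langle v_*\rangle^6$ and $|z|^\gamma\le C\langle v\rangle\langle v_*\rangle+|z|^\gamma\mathbf 1_{|z|<1}$. The last function is integrable, so (2.7) follows from Young's inequality and (2.5). $\square$

## 3. Behavior at infinity

### 3.1. Reduction to a forced Euler system

Let $F$ be a D-solution. If $d=2$, assume (B). Extend $F$ to $\{|x|\le R_0\}$ by a fixed Maxwellian, and put $G=F-M_F$.

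Let $\mathfrak d(x)=\min\{1,D(F)^{1/2}\}$ for $|x|>R_0+1$, and $\mathfrak d(x)=1$ otherwise. Then $\mathfrak d\in L^2\cap L^\infty$. If $Y$ and $r$ are bounded and $\nabla\cdot Y=r$ in $\Omega$, multiplication by a cutoff gives
$$\nabla\cdot Y=r+O(\mathfrak d^2)+\nabla\cdot O(\mathfrak d^2)\qquad\text{in }\mathbb R^d. \tag{3.1}$$

Write
$$\log M_F=V_0+\sum_{i=1}^3V_iv_i+V_4|v|^2 .$$
The field $V$ takes values in a compact convex subset of $\{V_4<0\}$. Let $\eta\ge0$ be a radial mollifier supported in the unit ball.

**Lemma 3.1.** *We have $\nabla V\in H^{-1}(\mathbb R^d)$. Consequently, $\nabla(\eta*V)\in L^2$ and $V-\eta*V\in L^2$.*

*Proof.* Let $m_0>0$ be a lower bound for $M_F$ on $\{|v|\le1\}$. Choose $\ell\in C^1([0,\infty))$ equal to $\log$ on $[m_0,\infty)$. For $\phi\in C_c^\infty(\{|v|<1\})$, Lemma 4.1 gives, in $\Omega$,
$$\nabla\cdot\int v\phi\log M_F\,dv=\int\phi\,\ell'(F)Q(F,F)\,dv-\nabla\cdot\int v\phi\,\big(\ell(F)-\ell(M_F)\big)\,dv .$$
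By (2.5) and (3.1), the left side equals $O(\mathfrak d)+\nabla\cdot O(\mathfrak d)$ in $\mathbb R^d$. So it belongs to $H^{-1}$. It also equals
$$\int\phi\,\big(v_j\partial_jV_0+v_iv_j\partial_jV_i+|v|^2v_j\partial_jV_4\big)\,dv .$$
The polynomials $v_j$, $v_iv_j$ $(i\le j)$ and $|v|^2v_j$ are linearly independent. Taking $\phi$ in a dual family, we find that
$$\nabla V_0,\qquad\nabla V_4,\qquad E_{ij}=\partial_iV_j+\partial_jV_i\quad(1\le i,j\le3)$$
all belong to $H^{-1}$.

For $1\le i\le3$ we have $2\Delta\partial_kV_i=\partial_k(2\partial_jE_{ij}-\partial_iE_{jj})$. Using Riesz transforms, we get $Z\in H^{-1}$ such that $\partial_kV_i-Z$ is harmonic. A harmonic function is unchanged by convolution with $\eta_R=R^{-d}\eta(\cdot/R)$. On the other hand,
$$|\eta_R*\partial_kV_i|\le C/R,\qquad |\eta_R*Z|\le\|\eta_R\|_{H^1}\|Z\|_{H^{-1}},$$
and both tend to zero as $R\to\infty$. Thus $\partial_kV_i=Z$, and $\nabla V\in H^{-1}$. This gives $\nabla(\eta*V)\in L^2$.

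Finally, let $\kappa$ be the gradient of the Newtonian potential of $\delta_0-\eta$. It is integrable and, since $\eta$ is radial, compactly supported. It satisfies $|\hat\kappa|\le C\langle\xi\rangle^{-1}$. Hence $V-\eta*V=\kappa_j*\partial_jV\in L^2$. $\square$

If $d=3$, Sobolev's inequality gives a constant $V_\infty$ with $\eta*V-V_\infty\in L^6$. Since $\eta*V$ is Lipschitz, it tends to $V_\infty$ at infinity. So $V_\infty$ defines a Maxwellian $M_\infty$.

If $d=2$, let $V_\infty$ correspond to the Maxwellian in (B). By (B) and the uniform decay in $v$, the moments of $F$ converge in the mean on unit balls. The same is then true of $V$.

In both cases put $\mu=M_\infty$ and define
$$M_F=\mu\,e^{W\cdot\psi},\qquad w=\eta*W,\qquad \mathfrak e=\mathfrak d+|W-w| .$$
The field $W$ is a linear function of $V-V_\infty$. We have shown that
$$\mathfrak e,\ \nabla w\in L^2\cap L^\infty,\qquad \lim_{|x|\to\infty}\int_{|y-x|<1}|W|\,dy=0,\qquad w\in L^6\ \text{ if }d=3. \tag{3.2}$$
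In particular, $w\to0$ at infinity. By (2.5),
$$\|F-\mu\|_{L^1_v}\le C(|w|+\mathfrak e). \tag{3.3}$$

Introduce the Euler fluxes and the relative entropy flux,
$$\Phi_j(W)=\int v_j\psi\,\mu e^{W\cdot\psi}dv=\Phi_j(0)+A_jW+N_j(W),$$
$$\Psi_j(W)=\int v_j\,h(\mu e^{W\cdot\psi}|\mu)\,dv=\tfrac12W\cdot A_jW+O(|W|^3).$$
Here $N_j(W)=O(|W|^2)$. The kinetic fluxes are
$$J_j=\int v_j\psi F\,dv=\Phi_j(W)+\mathcal G_j,\qquad \mathcal G_j=\int X_jG\,dv=O(\mathfrak d).$$
The distribution $\partial_jJ_j$ is supported in $\{|x|\le R_0\}$ and has total mass $\mathcal J$. Therefore
$$\partial_j\Phi_j(w)=\partial_jH_j+S,\qquad H_j=\Phi_j(w)-\eta*J_j,\qquad S=\eta*\partial_jJ_j\in C_c^\infty . \tag{3.4}$$
Since $J-\Phi(w)=O(\mathfrak e)$ and $\nabla\Phi(w)\in L^2$, the smooth field $H$ satisfies $H,\nabla H\in L^2\cap L^\infty$. In particular, $H\to0$ at infinity.

Let $\chi_R=\chi(\cdot/R)$, where $0\le\chi\le1$ is smooth, equals $1$ on $\{|x|\le1\}$ and vanishes on $\{|x|\ge2\}$.

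**Lemma 3.2.** *If $\int\nabla\chi_R\cdot\Psi(w)\,dx\to0$ as $R\to\infty$, then (1.4) holds.*

*Proof.* Let $J^h=\int v\,h(F|\mu)\,dv$. By Lemma 4.1, $\nabla\cdot J^h=-D(F)$ in $\Omega$. So, for large $R$,
$$\int\zeta\chi_RD(F)\,dx=\mathcal F_\zeta[h(F|\mu)]+\int\nabla\chi_R\cdot J^h\,dx .$$
We have the identity
$$h(F|\mu)=h(F|M_F)+G\,W\cdot\psi+h(M_F|\mu).$$
Together with (2.5), it gives $|J^h-\Psi(w)|\le C(|w|\mathfrak e+\mathfrak e^{4/3})$.

Let $\mathcal A_R=\{R<|x|<2R\}$. Apply Hölder's inequality, using $w\in L^6$ if $d=3$ and $w\in L^\infty$ if $d=2$. We get
$$\frac1R\int_{\mathcal A_R}(|w|\mathfrak e+\mathfrak e^{4/3})\,dx\le C\|\mathfrak e\|_{L^2(\mathcal A_R)}+C\|\mathfrak e\|_{L^2(\mathcal A_R)}^{4/3}\to0 .\qquad\square$$

### 3.2. Three-dimensional flows

Assume (A). The symmetric matrix $A(\xi)$ has the eigenvalues of the Euler system: $u_\infty\cdot\xi$, with multiplicity three, and $u_\infty\cdot\xi\pm c_\infty|\xi|$. Let $\lambda(\xi)$ be the smallest of their moduli. We call a matrix Fourier multiplier $\mathcal T$ *admissible* if its symbol is bounded by a multiple of
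$$m(\xi)=\big(|\xi|^2+\lambda(\xi)\big)^{-1}.$$
Lemma 4.2 gives the mapping properties of such operators.

Since $DN_j(0)=0$, we may write
$$\partial_jN_j(w)=\mathcal Vw,\qquad |\mathcal V|\le C|\nabla w|\in L^2\cap L^\infty .$$

**Proposition 3.3.** *Under (A), $w\in L^4$ and (1.4) holds.*

*Proof.* Subtract $\Delta w$ from both sides of (3.4):
$$(A_j\partial_j-\Delta)w=-\mathcal Vw+\partial_j(H_j-\partial_jw)+S .$$
The multiplier $\mathcal T_0$ with symbol $(iA(\xi)+|\xi|^2)^{-1}$ is admissible. We have $\mathcal Vw\in L^{3/2}$, so by Lemma 4.2, $\mathcal T_0$ maps each term on the right into $L^6$.

A tempered solution of the homogeneous equation has spectrum in $\{0\}$. It is thus a polynomial, and it vanishes if it lies in $L^6$. Hence
$$w+\mathcal T_0(\mathcal Vw)=\mathcal T_0\partial_j(H_j-\partial_jw)+\mathcal T_0S\in L^4\cap L^6 .$$
The last part of Lemma 4.2 gives $w\in L^4$.

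It follows that $R^{-1}\int_{\mathcal A_R}|w|^3\le CR^{-1/4}$. By Lemma 3.2, it remains to treat the quadratic part of $\Psi$.

We have $N(w)\in L^2$ and $\nabla\Delta^{-1}S\in L^2(\mathbb R^3)$. So (3.4) takes the form $A_j\partial_jw=\partial_j\tilde H_j$ with $\tilde H\in L^2$. Therefore
$$\frac12\int\partial_j\chi_R\;w\cdot A_jw\,dx=\int\partial_j(\chi_Rw)\cdot\tilde H_j\,dx\longrightarrow\int\partial_jw\cdot\tilde H_j\,dx ,$$
because $\|w\nabla\chi_R\|_2\le CR^{-1/4}\|w\|_4$.

Away from the origin, $\hat w$ is a function with $|\xi|\hat w\in L^2$, and $\xi_j\widehat{\tilde H_j}=A(\xi)\hat w$. By Plancherel's theorem, the limit above is a real multiple of $i\int\overline{\hat w}\cdot A(\xi)\hat w\,d\xi$. This number is purely imaginary, while the limit is real. So the limit is zero. $\square$

### 3.3. Supersonic plane flows

**Proposition 3.4.** *Under (B), (1.4) holds.*

*Proof.* Rotate the plane so that $u_{\infty,2}=0$ and $u_{\infty,1}>c_\infty$, and write $(t,y)=(x_1,x_2)$.

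*Step 1: characteristic form.* The matrix $A_1$ is invertible, so $\Phi_1$ is a diffeomorphism near $0$. Also $\eta*J_1\to\Phi_1(0)$ at infinity. Define $\tilde w$ by
$$\Phi_1(\tilde w)=\Phi_1(0)+\zeta_1\big(\eta*J_1-\Phi_1(0)\big),$$
where the cutoff $\zeta_1$ vanishes on a large ball. By enlarging that ball, we make $\|\tilde w\|_\infty$ as small as we wish.

The field $\tilde w$ is smooth and tends to $0$ at infinity, and $\tilde w-w\in L^2$. It solves
$$\partial_t\Phi_1(\tilde w)+\partial_y\Phi_2(\tilde w)=\partial_yH^*+S^*,$$
where $H^*=\Phi_2(\tilde w)-\eta*J_2$ and $S^*\in C_c^\infty$. Put
$$\omega=|\nabla\tilde w|+|H^*|+|S^*|^{1/2}\in L^2\cap L^\infty .$$

Let $(\rho,u,T)$ be the parameters of $\mu e^{\tilde w\cdot\psi}$. Set $p=\rho T$ and $(u_1,u_2)=U(\cos\vartheta,\sin\vartheta)$, and define the Mach angle $\alpha$ by $\sin\alpha=c/U$. Let $s=(s_1,s_2,s_3)$ be the deviations of
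$$\log(T^{3/2}/\rho),\qquad \tfrac52T+\tfrac12|u|^2,\qquad u_3$$
from their values at infinity. Then $(p,\vartheta,s)$ are local coordinates on the state space. Put
$$\lambda_\pm=\tan(\vartheta\pm\alpha),\qquad\Lambda=\frac{\cot\alpha}{\rho U^2}.$$
The function $\Lambda$ depends only on $(p,s)$.

By the characteristic form of the steady Euler equations [8], each of
$$\nabla\cdot(\rho u),\qquad\rho u\cdot\nabla s_i,\qquad(\partial_t+\lambda_\pm\partial_y)\vartheta\pm\Lambda\,(\partial_t+\lambda_\pm\partial_y)p \tag{3.5}$$
is a linear combination of the components of $\partial_t\Phi_1(\tilde w)+\partial_y\Phi_2(\tilde w)$. The coefficients are smooth functions of $\tilde w$. So each expression in (3.5) equals $\partial_yO(\omega)+O(\omega^2)$.

Define
$$z_\pm=\vartheta\pm\int_{p_\infty}^p\Lambda(p',0)\,dp',$$
and let $\lambda_\pm^0(z_+,z_-)$ be $\lambda_\pm$ evaluated at $s=0$. Then
$$\mathcal R_\pm:=(\partial_t+\lambda^0_\pm\partial_y)z_\pm=\partial_yO(\omega)+O(\omega^2+|s|\omega). \tag{3.6}$$

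*Step 2: truncated densities.* For $\epsilon,\epsilon'\in(0,1)$, let
$$\Sigma^2=\sum_{i}(|s_i|-\epsilon')_+^2,\qquad Z=(|z_+|-\epsilon)_+,\qquad\Sigma\ge0 .$$
These functions are Lipschitz and compactly supported. All constants below are independent of $\epsilon$ and $\epsilon'$.

The density $\mathsf a=\frac12\rho u_1\Sigma^2$ satisfies, by (3.5),
$$\partial_t\mathsf a+\partial_y\mathsf a^\sharp=O(\omega^2),\qquad\mathsf a^\sharp=\mathsf a\tan\vartheta+O(\Sigma\omega). \tag{3.7}$$

To treat $z_+$, let $k(z_+,z_-)>0$ solve the linear ordinary differential equation
$$\partial_{z_-}(k\lambda_+^0)=\lambda_-^0\,\partial_{z_-}k,\qquad k(z_+,0)=1 .$$
This is possible because $\lambda_+^0\ne\lambda_-^0$. With this choice the terms containing $\partial_yz_-$ cancel:
$$\partial_tk+\partial_y(k\lambda_+^0)=(\partial_{z_+}k)\,\mathcal R_++(\partial_{z_-}k)\,\mathcal R_-+k\,(\partial_{z_+}\lambda_+^0)\,\partial_yz_+ .$$
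Moreover, $\frac12Z^2\partial_yz_+=\partial_y(\frac16Z^3\operatorname{sgn}z_+)$. Using (3.6), we find that $\mathsf b=\frac12kZ^2$ satisfies
$$\partial_t\mathsf b+\partial_y\mathsf b^\sharp=O(\Theta_\epsilon),\qquad\mathsf b^\sharp=\lambda_+^0\mathsf b+O(Z^3+Z\omega), \tag{3.8}$$
where
$$\Theta_\epsilon=\omega^2+Z|s|\omega+Z^3\omega .$$

Let $n_\epsilon=\iint\Theta_\epsilon\,dy\,dt$, which is finite. Integrate (3.7) and (3.8) from $+\infty$ if $t\ge0$, and from $-\infty$ if $t<0$. This gives
$$\int\Sigma^2(t,y)\,dy\le C\iint_{|\tau|>|t|}\omega^2\,dy\,d\tau,\qquad\int Z^2(t,y)\,dy\le C\iint_{|\tau|>|t|}\Theta_\epsilon\,dy\,d\tau . \tag{3.9}$$

*Step 3: interaction estimate.* The functional
$$I(t)=\iint_{y<y'}\mathsf b(t,y)\,\mathsf a(t,y')\,dy\,dy'$$
has compact support in $t$. Differentiate it with (3.7) and (3.8), integrate in $t$, and use (3.9). We obtain
$$\Big|\iint(\mathsf a\,\mathsf b^\sharp-\mathsf b\,\mathsf a^\sharp)\,dy\,dt\Big|\le Cn_\epsilon .$$
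For small $\tilde w$, the difference $\lambda_+^0-\tan\vartheta$ is bounded below by a positive constant, and the term $O(\Sigma^2Z^3)$ can be absorbed. Hence, for some $c_1>0$,
$$\mathsf a\,\mathsf b^\sharp-\mathsf b\,\mathsf a^\sharp\ge c_1\Sigma^2Z^2-C\omega^2 .$$
Letting $\epsilon'\to0$ gives $\||s|Z\|_2^2\le Cn_\epsilon$.

Next, $\|Z\|_{L^\infty_y}^2\le2\|Z\|_{L^2_y}\|\partial_yZ\|_{L^2_y}$. Together with (3.9), this yields
$$\|Z^3\|_2\le C\sup_t\|Z\|_{L^2_y}^2\,\|\partial_yZ\|_2\le Cn_\epsilon .$$
Inserting both bounds into the definition of $n_\epsilon$, we find, for every $R$,
$$n_\epsilon\le C_R+Cn_\epsilon^{1/2}+Cn_\epsilon\|\omega\|_{L^2(|x|>R)} ,$$
with $C$ independent of $R$. Fixing $R$ large shows that $n_\epsilon$ is bounded uniformly in $\epsilon$.

*Step 4: conclusion.* By monotone convergence, $\Theta_0=\omega^2+|z_+||s|\omega+|z_+|^3\omega$ is integrable. Letting $\epsilon,\epsilon'\to0$ in (3.9), we see that $\|s(t)\|_{L^2_y}$ and $\|z_+(t)\|_{L^2_y}$ are bounded and tend to $0$ as $|t|\to\infty$.

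The same argument applies to $z_-$, with the opposite sign in Step 3. Since $(z_+,z_-,s)$ are local coordinates and $w-\tilde w\in L^2$,
$$\int_{|t|<2R}\int|w|^2\,dy\,dt=o(R).$$
As $|\Psi(w)|\le C|w|^2$, Lemma 3.2 applies. $\square$

### 3.4. The far field in three dimensions

Assume (A) again. The next lemma rests on the coupling condition of Shizuta and Kawashima [23].

**Lemma 3.5.** *For small $\xi\ne0$, the matrix $\mathcal P(\xi)$ is invertible and $|\mathcal P(\xi)^{-1}|\le Cm(\xi)$.*

*Proof.* Let $n$ be a unit vector. By (2.2), $\Gamma(n)$ is symmetric and nonnegative, and $y\cdot\Gamma(n)y=0$ only if $y\cdot n_jX_j=0$. If also $A(n)y=0$, then $(v\cdot n)(y\cdot\psi)\equiv0$, so $y=0$. By compactness, there is $c_2>0$ such that
$$|A(n)y|^2+\bar y\cdot\Gamma(n)y\ge c_2|y|^2\qquad\text{for all } y\in\mathbb C^5,\ |n|=1.$$

Let $\xi=rn$ and $\mathcal P(\xi)y=g$. Then
$$\bar y\cdot\Gamma(n)y\le r^{-2}|g||y|,\qquad|A(n)y|\le r^{-1}|g|+Cr|y| .$$
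For small $r$, these three inequalities give $r^2|y|\le C|g|$. Then also
$$\lambda(\xi)|y|\le|A(\xi)y|\le|g|+Cr^2|y|\le C|g| .\qquad\square$$

So the multiplier $\mathcal T$ with symbol $\varphi\mathcal P^{-1}$ is admissible. By Lemma 4.2, this symbol lies in $L^p$ for $1\le p<2$. The Hausdorff–Young inequality gives $\mathcal E\in L^q$ for $2<q\le\infty$.

**Proposition 3.6.** *Under (A), $W-\mathcal E\mathcal J\in L^2(\mathbb R^3)$.*

*Proof.* Test (1.1) against $\hat X_j$. By Lemma 4.1 and (2.7),
$$\partial_k\int v_k\hat X_jF\,dv=-\mathcal G_j+O(|W|\mathfrak d+\mathfrak d^2)\qquad\text{in }\Omega .$$
Since $\hat X_j$ is orthogonal to the invariants, (2.5) gives
$$\int v_k\hat X_jF\,dv=\text{const}+\Gamma_{jk}W+O(|W|^2+\mathfrak d).$$
Use (3.1) to extend the resulting formula for $\mathcal G_j$ to $\mathbb R^3$, and substitute it into $J_j=\Phi_j(W)+\mathcal G_j$. Since $N(W)-N(w)=O(|w|\mathfrak e+\mathfrak e^2)$, we obtain
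$$(A_j\partial_j-\Gamma_{jk}\partial_j\partial_k)W=\partial_jJ_j-\partial_jN_j(w)+\nabla\cdot O(|w|\mathfrak e+\mathfrak e^2)+\nabla^2O(|w|^2+\mathfrak e). \tag{3.10}$$

We apply $\mathcal T$ to each term on the right.

- By Proposition 3.3, $|w|\mathfrak e+\mathfrak e^2\in L^{4/3}$ and $|w|^2+\mathfrak e\in L^2$. So the last two terms are mapped into $L^2$.
- The Fourier transform of $\partial_jJ_j$ is $\mathcal J+O(|\xi|)$, and $|\xi|m\in L^2_{\rm loc}$. So the first term is mapped to $\mathcal E\mathcal J$ plus an $L^2$ function.
- The second term is $-\mathcal Vw\in L^{4/3}$, and it is mapped into $L^4$.

As in Proposition 3.3, the sum of these images is the function with Fourier transform $\varphi\widehat W$. Indeed, the difference is a polynomial lying in $L^2+L^4$. That function differs from $w$ by an element of $L^2$, by (3.2). Hence
$$w+\mathcal T(\mathcal Vw)=\mathcal E\mathcal J+r,\qquad r\in L^2. \tag{3.11}$$

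All other terms in (3.11) lie in $L^4$, so $r\in L^2\cap L^4$. By the last part of Lemma 4.2, $w\in L^q$ for every $q\in(2,4)$. Taking $q=8/3$ gives $N(w)\in L^{4/3}$. Therefore $\mathcal T(\mathcal Vw)=\mathcal T\partial_jN_j(w)\in L^2$. The proposition follows from (3.11) and $W-w\in L^2$. $\square$

### 3.5. Proof of the main theorems

*Proof of Theorem 1.2.* The $L^6$ assertion follows from (3.2) and (3.3). The limit is unique because no nonzero constant belongs to $L^6(\Omega)$.

Let $u_\infty\neq0$. By Proposition 3.6, the bounded field $W$ lies in $L^q$ for all $q>2$. Also, by (2.5),
$$\|F-\mu(1+\psi\cdot W)\|_{L^1_v}\le C(|W|^2+\mathfrak d)\in L^2 .$$
This proves (1.2) and (1.3).

Now suppose that $\mathfrak m=0$ and $(\mathbf f,\mathcal Q)\neq0$. For a unit vector $n$, the eigenvectors $y$ of $A(n)$ with eigenvalue $u_\infty\cdot n$ are those for which $y\cdot\psi$ is a combination of
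$$|v-u_\infty|^2-5T_\infty\qquad\text{and}\qquad a\cdot(v-u_\infty),\quad a\perp n .$$
As $n$ ranges over the unit vectors perpendicular to $u_\infty$, these functions and the constant $1$ span all the invariants. Hence $y\cdot\mathcal J\ne0$ for some such eigenvector, at some $n_0\perp u_\infty$.

Extend it to a smooth family of eigenvectors $y(n)$ for $n$ near $n_0$. For $\xi=|\xi|n$, we have
$$|y\cdot\mathcal J|=|y\cdot\mathcal P\,\mathcal P^{-1}\mathcal J|\le C\big(|u_\infty\cdot\xi|+|\xi|^2\big)\,|\mathcal P(\xi)^{-1}\mathcal J| .$$
In a small cone around $n_0$, the integral of $|\mathcal P^{-1}\mathcal J|^2$ is therefore at least a positive multiple of
$$\int_0^{r_0}\int_0^{\tau_0}\frac{d\tau\,dr}{(\tau+r)^2}=\infty .$$
So the bounded function $\mathcal E\mathcal J$ is not in $L^2$. By (1.3), neither is $\|F-M_\infty\|_{L^1_v}$. $\square$

*Proof of Theorem 1.3.* Identity (1.4) is contained in Propositions 3.3 and 3.4. To get (1.5), expand $h(F|M_\infty)$ using
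$$-\log M_\infty=\text{const}+\frac{|v|^2}{2T_\infty}-\frac{u_\infty\cdot v}{T_\infty},$$
and note that $\mathfrak m=0$ and $\mathcal F_\zeta[M_\infty]=0$.

Suppose now that $F$ solves (1.1) on $\mathbb R^d$ with the stated upper bound. Test $\nabla\cdot J^h=-D(F)$ against $1-\zeta$:
$$\int(1-\zeta)D(F)\,dx=-\mathcal F_\zeta[h(F|M_\infty)].$$
Adding (1.4) shows that $D(F)=0$ almost everywhere. Hence $Q(F,F)=0$, and $F(\cdot,v)$ is invariant under translations along $\bar v=(v_1,\dots,v_d)$.

In $\Omega$ we have $F=M_F$, so $|F-M_\infty|\le C|W|$ there. For almost every $v$, every $x$ and all large $\tau$, it follows that
$$\int_{|y-x|<1}|F(y,v)-M_\infty(v)|\,dy\le C\int_{|y-x-\tau\bar v|<1}|W(y)|\,dy .$$
By (3.2), the right side tends to zero as $\tau\to\infty$. Thus $F=M_\infty$. $\square$

## 4. Appendix

**Lemma 4.1.** *Let $0\le F\le K\langle v\rangle^{-20}$ solve (1.1) in distributions on an open set. Let $\phi(v)$ be measurable with $|\phi|\le C\langle v\rangle^6$, and let $\ell\in C^1([0,\infty))$. Then, in distributions,*
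$$\nabla\cdot\int v\phi F\,dv=\int\phi\,Q(F,F)\,dv,\qquad v\cdot\nabla\ell(F)=\ell'(F)\,Q(F,F),$$
$$\nabla\cdot\int vF\log F\,dv=-D(F).$$
*The right side of the first identity vanishes if $\phi$ is a collision invariant.*

*Proof.* By (2.1), the gain and loss terms are bounded in $L^1(\langle v\rangle^6dv)$, uniformly in $x$. For almost every $v$, the equation holds in distributions in $x$, with a locally integrable right side. The first identity follows by integration in $v$, and the second by mollification in $x$.

For the third, apply the chain rule to $F_\epsilon=F+\epsilon e^{-|v|^2}$:
$$\nabla\cdot\int vF_\epsilon\log F_\epsilon\,dv=\int\big(Q^+(F,F)-\nu_FF\big)\log F_\epsilon\,dv .$$
Let $\epsilon\downarrow0$. The left side converges in distributions. The loss term converges by dominated convergence, since $F|\log F_\epsilon|\le F|\log F|+CF$. The gain term $Q^+\log F_\epsilon$ decreases and is bounded above by $CQ^+$.

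By monotone convergence, $Q^+\log F$ is therefore integrable in $v$ and locally integrable in $x$, and the identity holds at $\epsilon=0$. All the integrals now converge absolutely, so the usual symmetrization gives $\int Q(F,F)\log F\,dv=-D(F)$. $\square$

We use Hörmander's theorem [17, Theorem 1.11] in the following form. A multiplier whose symbol is in $L^{r,\infty}$, $1<r<\infty$, is bounded from $L^p$ to $L^q$ whenever $1<p\le2\le q<\infty$ and $1/p-1/q=1/r$.

**Lemma 4.2.** *Let $d=3$ and $u_\infty\ne0$. Then $m\in L^{2,\infty}$ and $|\xi|m\in L^{4,\infty}$. Every admissible multiplier $\mathcal T$ has the bounds*
$$\mathcal T:L^p\to L^q\qquad\Big(1<p<2,\ \ \frac1q=\frac1p-\frac12\Big),$$
$$\mathcal T\nabla:L^2\to L^4\cap L^6,\qquad\mathcal T\nabla:L^{4/3}\to L^2,\qquad\mathcal T\nabla^2:L^2\to L^2 .$$
*Moreover, let $2<q<q_0<\infty$, $\mathcal V\in L^2$ and $w\in L^{q_0}\cap L^\infty$. If $w+\mathcal T(\mathcal Vw)\in L^q\cap L^{q_0}$, then $w\in L^q$.*

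*Proof.* For $n$ uniformly distributed on $\mathbb S^2$, the number $u_\infty\cdot n$ is uniformly distributed on $[-|u_\infty|,|u_\infty|]$. So the set $\{n:\lambda(n)<\tau\}$ has area at most $C\tau/|u_\infty|$, whatever the Mach number. In polar coordinates, this gives
$$|\{m>1/\tau\}|\le C\int_0^{\sqrt\tau}\frac\tau r\,r^2dr\le C\tau^2,\qquad|\{|\xi|m>1/\tau\}|\le C\int_0^\tau\tau\,r^2dr\le C\tau^4 .$$
In addition, $|\xi|m\le|\xi|^{-1}\in L^{3,\infty}$ and $|\xi|^2m\le1$. The mapping properties follow from the theorems of Hörmander and Plancherel.

For the last assertion, let $\mathcal V_R=\mathcal V\mathbf 1_{|x|>R}$. By Hölder's inequality, for large $R$ the operator $y\mapsto\mathcal T(\mathcal V_Ry)$ has norm at most $1/2$ on both $L^q$ and $L^{q_0}$.

The function $(\mathcal V-\mathcal V_R)w$ lies in $L^p$ for all $1\le p\le2$. Hence $w+\mathcal T(\mathcal V_Rw)\in L^q\cap L^{q_0}$. The Neumann series that recovers $w$ in $L^{q_0}$ then also converges in $L^q$. $\square$
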